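\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\cen}{cen}
\DeclareMathOperator{\Div}{Div}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\KK}{\mathbf K}
\newcommand{\pp}{\mathfrak p}
\newcommand{\kk}{\mathfrak k}
\newcommand{\dd}{\mathrm d}
\newcommand{\pa}{\partial}
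\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Geometric Milnor--Wood inequalities in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Milnor \cite{Mil} and Wood \cite{Woo} bounded the Euler number of a flat circle bundle over a closed surface in terms of the genus. When the holonomy lies in $\mathrm{PSL}_2(\R)$, this number measures the area swept out by an equivariant map to the hyperbolic plane. In that form the problem makes sense in every dimension.

Let $(Y,g)$ be a closed, connected, oriented Riemannian $n$-manifold. Let $X$ be a symmetric space of noncompact type of the same dimension, with volume form $\omega$, and let $\rho:\pi_1(Y)\to\Isom_+(X)$ be a representation by orientation-preserving isometries.

\begin{definition}
The volume of $\rho$ is $\vol(\rho)=\int_Y f^*\omega$, where $f:\wt Y\to X$ is any locally Lipschitz $\rho$-equivariant map.
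\end{definition}

We write $\Ent$ for the volume entropy, the exponential growth rate of the volume of balls in the universal cover. We scale the irreducible factors $X_i$ of $X$ so that $\Ent(X_i)^2/\dim X_i$ does not depend on $i$, and we call the resulting metric $g_0$. It has the least entropy among the symmetric metrics with the same volume form.

Besson, Courtois and Gallot \cite{BCG07} gave the optimal bound for $\vol(\rho)$ in terms of the entropy and volume of $Y$, and settled the case of equality, when every $X_i$ has rank one and dimension at least $3$. We extend their theorem to factors of arbitrary rank, with finitely many exceptions in each rank.

\begin{theorem}\label{main}
There are integers $n_0(r)$, $r\ge1$, with $n_0(1)=3$, for which the following holds. Assume that every irreducible factor of $X$ satisfies $\dim X_i\ge n_0(\operatorname{rank}X_i)$. Then, for all $(Y,g)$ and $\rho$ as above:
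\begin{itemize}
\item[i)] $\displaystyle|\vol(\rho)|\le\Big(\frac{\Ent(Y,g)}{\Ent(X,g_0)}\Big)^n\vol(Y,g)$.
\item[ii)] If $\vol(\rho)\ne0$, equality holds if and only if there is a $\rho$-equivariant homothety from $\wt Y$ onto $(X,g_0)$. In that case $\rho$ is injective, its image is a torsion-free cocompact lattice, and $Y$ is homothetic to $X/\rho(\pi_1(Y))$.
\end{itemize}
\end{theorem}

The new factors are the symmetric spaces of
\[
\mathrm{SO}(p,q),\qquad \mathrm{SU}(p,q),\qquad \mathrm{Sp}(p,q),\qquad q\ge2,\quad p\ge p_0(q).
\]
By Cartan's classification, these are all but finitely many of the irreducible spaces of rank $q$. The theorem contains the minimal entropy conjecture for their compact quotients.

\begin{corollary}\label{minent}
Let $(M,g_0)$ be a closed manifold covered by a space $X$ as in Theorem \ref{main}. Every metric $g$ on $M$ with $\vol(M,g)=\vol(M,g_0)$ satisfies $\Ent(M,g)\ge\Ent(M,g_0)$, with equality only if $g$ is isometric to $g_0$.
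\end{corollary}

This conjecture goes back to Katok, Gromov, and Besson, Courtois and Gallot; see \cite[Conjecture 1]{CF3}. It was proved in rank one in \cite{BCG95}, with a correction for the Cayley plane by Ruan \cite{Rua}. Products of rank one spaces of dimension at least $3$ are treated by Connell and Farb \cite{CF1} and in \cite{BCG07}. The inequality for products of hyperbolic planes is the subject of Merlin's paper \cite{Mer}. For most irreducible spaces of higher rank, Connell and Farb \cite{CF2} obtained the inequality up to a non-optimal constant. To our knowledge the optimal constant was not known for any irreducible space of rank at least $2$; the problem is recorded as open in \cite{Jan}. We also compute the spherical volume of the manifolds in Corollary \ref{minent}, which in higher rank is listed as an open problem by Song \cite{Son}.

The proof starts from the barycentre method of Douady and Earle \cite{DE} and of \cite{BCG95}. The Jacobian of the barycentre of a measure is controlled by $(\det H)^{1/2}/\det K$, where $H$ and $K$ are normalised averages of the squared differentials and of the Hessians of Busemann functions. In rank one $H$ determines $K$, and the quotient is at most $1$. In higher rank the quotient can exceed $1$, even for measures close to the uniform one (Remark \ref{fails}).

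We therefore change the map. We push the barycentre along a vector which is quadratic in finitely many moments of the measure. A Bochner formula, in the spirit of Matsushima's vanishing theorem \cite{Mat}, shows that a suitable divergence of this vector dominates the squared norm $N^2$ of those moments. For fixed $q$ and large $p$, the logarithm of the Jacobian of the ordinary barycentre exceeds its desired bound by $O(p^{-3})N^2$. A displacement with parameter $\eps\ll p^{-2}$ lowers it by about $\eps N^2$. The choice $\eps=p^{-5/2}$ thus gives the exact constant.

The method needs $p$ to be large compared with $q$, and we have not computed $p_0(q)$. It says nothing about $\mathrm{SL}_m(\R)/\mathrm{SO}(m)$, for instance, so the full conjecture is not settled here.

\section{Geometry of symmetric spaces}

In this section and the next, $X=G/\KK$ is irreducible of noncompact type and of dimension $n$. Its base point is $o$, and $\mathfrak g=\kk\oplus\pp$ is the Cartan decomposition. The standard facts used below can be found in \cite{Hel,Kna}. We write $\|\cdot\|$ for the Hilbert--Schmidt norm of an operator.

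\subsection{Busemann functions and entropy}

Let $\pa X$ be the Furstenberg boundary. Let $\nu_x$ be the probability measure on $\pa X$ invariant under the stabiliser of $x$, and put $\nu=\nu_o$. Then $\dd\nu_x/\dd\nu(\theta)=e^{-B_\theta(x)}$, where $B_\theta$ is $\Ent(X)$ times a Busemann function. Set
\[
u=-\nabla B_\theta,\qquad S=\nabla^2B_\theta,\qquad c=\Ent(X)^2/n .
\]
At $o$, the vector $u$ runs over the $\KK$-orbit of the vector $u_0$ dual to the sum of the positive roots, counted with multiplicity. Moreover $S=((\ad u)^2|_\pp)^{1/2}$. Hence $\tr S=|u|^2=cn$, and irreducibility gives
\begin{equation}\label{model}
\int u\otimes u\,\dd\nu=\int S\,\dd\nu=cI .
\end{equation}

For $\phi\in C^\infty(\pa X)$ and $w\in\mathfrak g$, put $\pa_w\phi(\theta)=\frac{\dd}{\dd t}\big|_{0}\phi(\exp(-tw)\theta)$. Viewing $u$ at $o$ as a function $\pa X\to\pp$, we have $\pa_vu=-Sv$ for $v\in\pp$. The action of $G$ on the densities $\phi\nu$ is a principal series representation, whose differential is
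\[
D_v=\pa_v+\ip uv\quad(v\in\pp),\qquad D_k=\pa_k\quad(k\in\kk).
\]
In particular $[D_v,D_w]=D_{[v,w]}$ and $\int D_v\phi\,\dd\nu=0$. We fix an orthonormal basis $(v_i)$ of $\pp$ and write $\pa_i,D_i$ for $\pa_{v_i},D_{v_i}$.

\subsection{Barycentre}

Let $\mathcal P\subset L^1(\pa X,\nu)$ be the set of absolutely continuous probability measures. We recall why, for $\mu\in\mathcal P$, the function $\int B_\theta\,\dd\mu(\theta)$ has a unique critical point $\bary(\mu)$; compare \cite{CF2}. For $v\ne0$, the real analytic functions $[u,v]$ and $\ip uv$ on $\pa X$ do not vanish identically. So $\int S\,\dd\mu$ and $\int u\otimes u\,\dd\mu$ are positive definite at every point, and the function is strictly convex. If $v\ne0$ lies in the closed positive chamber, then $B_\theta(\exp(tv)o)/t\to\ip{u_0}v>0$ for $\theta$ in the open Bruhat cell, which has full measure. The function therefore tends to infinity along every ray from $o$, and so it is proper.

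If $\bary(\mu)=\gamma o$ with $\gamma\in G$, we identify the tangent space at this point with $\pp$ by means of $\gamma$, and we write $\E[\phi]=\int\phi(\gamma^{-1}\theta)\,\dd\mu(\theta)$. We call these numbers the moments of $\mu$. Define
\[
H=c^{-1}\E[u\otimes u],\qquad K=c^{-1}\E[S],\qquad \tau=\|H-I\|^2 .
\]
The operators $H$ and $K$ are positive definite and have trace $n$.

Call a map $f$ on $\mathcal P$ \emph{regular} if it is locally the restriction of a $C^1$ map on an open subset of $L^1$. Borrowing a term from statistics \cite{Ham}, we say that a bounded function $\dot f$ on $\pa X$ is an \emph{influence function} of $f$ at $\mu$ if the derivative of $f$ in each direction $\xi\mu$ with $\int\xi\,\dd\mu=0$ equals $\int\xi\dot f\,\dd\mu$.

\begin{lemma}\label{influence}
The barycentre is regular. Suppose that $\bary(\mu)=o$, and compute the moments of nearby measures with $\gamma\in\exp\pp$. Then $\bary$ and $\E[\phi]$ have the influence functions
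\[
\psi=c^{-1}K^{-1}u\qquad\text{and}\qquad \phi+\sum_i\psi_i\,\E[\pa_i\phi].
\]
\end{lemma}

\begin{proof}
Apply the implicit function theorem to the equation $\int u\,\dd\mu=0$, whose derivative in the space variable is $-cK$. The second formula is the chain rule.
\end{proof}

The frames given by $\gamma\in\exp\pp$ are parallel along the geodesics through $o$. The lemma therefore computes covariant derivatives of tensors built from moments. Note that
\begin{equation}\label{sigma0}
\Sigma_0:=c\,\E[\psi\otimes\psi]=K^{-1}HK^{-1}.
\end{equation}

\subsection{Sharp barycentres}

The next definition lists the properties needed for Theorem \ref{main}. They do not depend on the scale of the metric.

\begin{definition}\label{sharp}
A \emph{sharp barycentre} on $X$ is a regular map $\cen:\mathcal P\to X$, equivariant under the identity component of $\Isom(X)$, with influence functions $\Psi_\mu$ such that the operators $\Sigma_\mu=c\int\Psi_\mu\otimes\Psi_\mu\,\dd\mu$ satisfy:
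\begin{itemize}
\item[a)] $\det\Sigma_\mu\le1$ for every $\mu$;
\item[b)] if $\det\Sigma_{\mu_k}\to1$, then $\tau(\mu_k)\to0$ and $\|\Sigma_{\mu_k}-I\|\to0$;
\item[c)] for some $\tau_1>0$, both $\Psi_\mu$ and an influence function of $\tau$ are bounded uniformly on $\{\tau\le\tau_1\}$.
\end{itemize}
\end{definition}

\begin{proposition}[\cite{BCG95,Rua}]\label{rankone}
If $X$ has rank one and $n\ge3$, then $\bary$ is a sharp barycentre.
\end{proposition}

\begin{proof}
By \cite[Proposition B.5]{BCG95}, and by \cite{Rua} for the Cayley plane, there is $a>0$ such that $(\det H)^{1/2}/\det K\le1-a\tau$. In rank one, $S$ is a fixed linear combination of $I$, $u\otimes u$ and $(\ad u)^2$. So $K$ is an affine function of $H$, equal to $I$ when $H=I$. The three properties now follow from Lemma \ref{influence} and \eqref{sigma0}.
\end{proof}

\subsection{The spaces $X_{p,q}$}

Let $\F$ be $\R$, $\mathbb C$ or $\mathbb H$, and let $d=\dim_\R\F$. For $p>q\ge2$, let $X_{p,q}$ be the symmetric space of $G=\mathrm U(p,q;\F)$. Here $\KK=\KK_p\times\KK_q$ with $\KK_m=\mathrm U(m;\F)$, and $n=dpq$.

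\emph{From now until the end of Section 3, $\F$ and $q$ are fixed. The letter $C$ denotes positive constants depending only on them, and $p$ is assumed large in terms of them.}

We identify $\pp$ with the $p\times q$ matrices over $\F$ by $v\mapsto\left(\begin{smallmatrix}0&v\\v^*&0\end{smallmatrix}\right)$. Matrices carry the inner product $\ip vw=\operatorname{Re}\tr v^*w$. On $\pp$ this is the restriction of the invariant form $\frac12\operatorname{Re}\tr(ww')$ of $\mathfrak g$, and we give $\kk$ the negative of that form. We have
\begin{equation}\label{bracket}
[v,w]=(vw^*-wv^*,\;v^*w-w^*v),\qquad |[v,w]|\le2|v||w|,\qquad \sum_iv_i^*v_i=dp\,I_q .
\end{equation}

The positive roots are $t_i\pm t_j$ $(i<j)$, $t_i$ and $2t_i$, with multiplicities $d$, $d(p-q)$ and $d-1$. The coordinates of $u_0$ are therefore
\[
\kappa+d(q+1-2i),\quad 1\le i\le q,\qquad\text{where }\kappa=dp+d-2 .
\]
In particular $\kappa$, $c$ and $|u|$ all lie between $p/C$ and $Cp$.

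A point of $\pa X$ is a maximal isotropic subspace $\{(U\eta,\eta):\eta\in\F^q\}$, with $U^*U=I_q$, together with a complete flag in $\F^q$. We encode the flag by the Hermitian matrix $A$ having the eigenvalues $d(q+1-2i)$ on its successive orthogonal lines. These traceless matrices form a compact connected manifold $\mathcal F$, which does not depend on $p$. By $\KK$-equivariance,
\begin{equation}\label{uformula}
u=U(\kappa+A).
\end{equation}
To first order, $\exp(-tv)$ sends $(U\eta,\eta)$ to $((U-tv)\eta,(1-tv^*U)\eta)$. Hence
\begin{equation}\label{motion}
\pa_vU=-v+Uv^*U,\qquad \pa_vA=L_A(v^*U),
\end{equation}
where $L_A(w)$ is the velocity of $A$ when the flag is moved by $1-tw$. The map $L$ is real linear in $w$, smooth in $A$, $\KK_q$-equivariant and independent of $p$. Thus $|\pa_vU|+|\pa_vA|\le C|v|$.

\subsection{Two differential identities}

We regard functions on $\mathcal F$ as functions on $\pa X$. They are annihilated by $\kk_p$.

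\begin{lemma}\label{identities}
\begin{itemize}
\item[i)] If $(k_\beta)$ is an orthonormal basis of $\kk$, then $\sum_iD_i^2=\sum_\beta\pa_{k_\beta}^2$.
\item[ii)] If $\sigma\in C^\infty(\mathcal F)$ and $k\in\kk_q$, then $\sum_iD_iD_{[k,v_i]}\sigma=-dp\,\pa_k\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
The Casimir operator $\sum D_i^2-\sum\pa_{k_\beta}^2$ acts by a scalar on a principal series \cite[Chapter VIII]{Kna}. On the constant function it gives $|u|^2-\tr S=0$. This proves i).

Since $\ad k$ is skew on $\pp$, the operator in ii) equals $\frac12D_w$ with $w=\sum_i[v_i,[k,v_i]]$. Now $[k,v]=-vk$, so by \eqref{bracket} the $\kk_q$-component of $w$ is $-2dp\,k$. The $\kk_p$-component annihilates $\sigma$.
\end{proof}

\section{The main estimate}

This section is devoted to the following result.

\begin{theorem}\label{key}
For every $q\ge2$ there is $p_0(q)$ such that $X_{p,q}$ has a sharp barycentre whenever $p\ge p_0(q)$.
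\end{theorem}

All constructions will be equivariant, so we compute at a measure $\mu$ with $\bary(\mu)=o$.

\subsection{Choice of the moments}

We first select finitely many functions on $\mathcal F$, independently of $p$.

Let $V$ be the real vector space of rows of length $q$ over $\F$. Write $U_j\in V$ for the $j$th row of $U$, so that $\sum_j|U_j|^2=q$. For $e\in V$, let $e^{(j)}\in\pp$ have $j$th row $e$ and all other rows zero. Let $\mathcal C=\R\oplus\mathcal C_0$ be the space of real $\KK_q$-finite functions on $\mathcal F$, where $\mathcal C_0$ consists of those of mean zero. Put $\mathcal R=V\otimes V\otimes\mathcal C$. We identify $e\otimes e'\otimes\sigma$ with the function $(a,b,A)\mapsto\ip ae\ip b{e'}\sigma(A)$ on $V\times V\times\mathcal F$. For $\varphi\in\mathcal R$ we set $\varphi_{jl}=\varphi(U_j,U_l,A)$.

For $a,e\in V$, define an operator on $\mathcal C$ by
\[
\Lambda_{a,e}\sigma=\ip{a(\kappa+A)}e\,\sigma+\dd\sigma\big(L_A(e^*a)\big).
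\]
By \eqref{motion}, $\pa_{e^{(j)}}U_l=U_le^*U_j-\delta_{jl}e$. It follows that $D_{e^{(j)}}\sigma=\Lambda_{U_j,e}\sigma$ and
\[
D_{e^{(j)}}D_{e'^{(l)}}\sigma=\Lambda_{U_j,e}\Lambda_{U_l,e'}\sigma+\Lambda_{U_le^*U_j,e'}\sigma-\delta_{jl}\Lambda_{e,e'}\sigma ,
\]
where the rows are treated as constants in the composition. Expanding in powers of $\kappa$, we obtain linear maps $T_1,T_2:\mathcal R\to\mathcal R$ and $T_3,T_4:\mathcal R\to\mathcal C$ such that, for $\varphi=e\otimes e'\otimes\sigma$,
\begin{equation}\label{expansion}
\kappa^2\varphi_{jl}+\kappa(T_1\varphi)_{jl}+(T_2\varphi)_{jl}+\delta_{jl}(\kappa T_3\varphi+T_4\varphi)=
\begin{cases}
D_{e^{(j)}}D_{e'^{(l)}}\sigma&\text{if }\sigma\in\mathcal C_0,\\
\ip u{e^{(j)}}\ip u{e'^{(l)}}&\text{if }\sigma=1.
\end{cases}
\end{equation}
For $\sigma=1$ the maps are defined by expanding \eqref{uformula}, and $T_3\varphi=T_4\varphi=0$. All four maps are $\KK_q$-equivariant and independent of $p,j,l$.

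In the same way, $Sv=-\pa_vu$ gives
\begin{equation}\label{Sformula}
\ip{Se^{(j)}}{e'^{(l)}}=\delta_{jl}\ip{e(\kappa+A)}{e'}-\kappa\varphi'_{jl}-\varphi''_{jl},
\end{equation}
where
\[
\varphi'(a,b,A)=\ip{be^*a}{e'},\qquad \varphi''(a,b,A)=\ip{be^*aA+bL_A(e^*a)}{e'}.
\]
Here $\varphi'\in V\otimes V\otimes1$. Also $\varphi''\in\mathcal R$, because the coordinates of an equivariant map from $\mathcal F$ to a finite-dimensional representation are $\KK_q$-finite.

Since $\mathcal F$ is homogeneous, every $\KK_q$-isotypic component of $\mathcal R$ has finite dimension. Let $\mathcal R_0$ be a finite sum of such components which contains $V\otimes V\otimes1$ and all the functions $\varphi''$. It is stable under $T_1$ and $T_2$. Next choose a finite-dimensional invariant subspace $W\subset\mathcal C_0$ so large that
\begin{itemize}
\item $\mathcal R_0\subset V\otimes V\otimes(\R\oplus W)$;
\item $\R\oplus W$ contains $T_3\mathcal R_0$, $T_4\mathcal R_0$ and the real coordinates of $A$ and $A^2$.
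\end{itemize}
Let $(\sigma_\alpha)$ be an $L^2$-orthonormal basis of $W$. Consider the arrays of functions
\[
\Phi_0=(\sigma_\alpha)_\alpha,\qquad \Phi_1=(D_i\sigma_\alpha)_{i,\alpha},\qquad \Phi_2=(D_iD_j\sigma_\alpha)_{i,j,\alpha},
\]
with their Euclidean norms, and put
\[
M_r=\E[\Phi_r],\qquad N^2=|M_0|^2+p^{-1}|M_1|^2+p^{-2}|M_2|^2 .
\]
These moments vanish for $\mu=\nu$. The formulas above, together with $|\varphi_{jl}|\le C|U_j||U_l|$ for each fixed $\varphi$, give
\begin{equation}\label{crude}
|\Phi_r|\le Cp^r,\qquad |\pa_v\Phi_r|\le Cp^r|v|,\qquad N\le Cp .
\end{equation}
Moreover $|\E[D_v\sigma_\alpha]|\le C\,\E[\ip uv^2]^{1/2}+C|v|$, so
\begin{equation}\label{M1}
|M_1|\le C\sqrt p\qquad\text{if }H\le2I .
\end{equation}

\subsection{The Jacobian of the ordinary barycentre}

\begin{lemma}\label{Kbound}
For every $\mu\in\mathcal P$,
\begin{align}
\|K-I\|&\le C\big(p^{-1/2}+p^{-1}\sqrt\tau\big),\label{K1}\\
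\|K-I\|&\le\big(\tfrac12+Cp^{-1}\big)\sqrt\tau+Cp^{-3/2}N.\label{K2}
\end{align}
\end{lemma}

\begin{proof}
For $\varphi\in\mathcal R_0$, let $m(\varphi)$ be the $p\times p$ matrix with entries $\int\varphi_{jl}\,\dd(\mu-\nu)$. Let $\mathfrak m$ be the maximum of $\|m(\varphi)\|$ on the unit ball of a fixed norm on $\mathcal R_0$. Since $\sum|U_j|^2=q$, we have $\mathfrak m\le C$.

Integrate \eqref{expansion} against $\mu-\nu$ and use \eqref{model}. The case $\sigma=1$ shows that $\kappa\|m(\varphi')\|\le C(\sqrt\tau+\mathfrak m)$ for unit vectors $e,e'$. Now integrate \eqref{Sformula}. We have $\int A\,\dd\nu=0$, and by \eqref{bracket} right multiplication by a $q\times q$ matrix $A'$ has Hilbert--Schmidt norm $\sqrt{dp}\,|A'|$ on $\pp$. Therefore
\begin{equation}\label{K0}
c\,\|K-I\|\le\sqrt{dp}\,|\E[A]|+C(\sqrt\tau+\mathfrak m).
\end{equation}
This proves \eqref{K1}.

For a general $\varphi$ in the unit ball of $\mathcal R_0$, the integrated form of \eqref{expansion} and the choice of $W$ give
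\[
\kappa^2\|m(\varphi)\|\le C\big(\kappa\,\mathfrak m+\kappa\sqrt p\,|M_0|+|M_2|+c\sqrt\tau\big).
\]
Take the maximum over $\varphi$ and absorb the first term on the right. We get
\begin{equation}\label{mbound}
\mathfrak m\le C\big(p^{-1/2}N+p^{-1}\sqrt\tau\big).
\end{equation}
Finally, let $A'$ be Hermitian with $|A'|=1$. The Hilbert--Schmidt product of $c(H-I)$ with right multiplication by $A'$ is
\[
\int\ip{uA'}u\,\dd(\mu-\nu)=\int\ip{A'}{2\kappa A+A^2}\,\dd(\mu-\nu).
\]
Hence $2\kappa|\E[A]|\le c\sqrt{dp}\sqrt\tau+C|M_0|$. Insert this and \eqref{mbound} in \eqref{K0}. Since $dp/(2\kappa)\le\frac12+C/p$, we obtain \eqref{K2}.
\end{proof}

Put $J_0=\frac12\log\det\Sigma_0$ and $\tau_0=1/100$. When $\tau\le\tau_0$, the eigenvalues of $H$ lie in $[0.9,1.1]$. By \eqref{K1}, so do those of $K$.

\begin{lemma}\label{J0}
\begin{itemize}
\item[i)] If $\tau\le\tau_0$, then $J_0\le-\tau/20+Cp^{-3}N^2$.
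\item[ii)] If $\tau\ge\tau_0$, then $J_0\le-\tau_0/20$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\vartheta(\lambda)=\lambda-1-\log\lambda$ satisfies
\begin{equation}\label{theta}
\frac{(\lambda-1)^2}{2\max(1,\lambda)}\le\vartheta(\lambda)\le\frac{(\lambda-1)^2}{2\min(1,\lambda)} .
\end{equation}
Put $\Theta_H=\tr\vartheta(H)=-\log\det H$, and define $\Theta_K$ in the same way. Then $J_0=\Theta_K-\frac12\Theta_H$.

i) By \eqref{K2}, $\|K-I\|^2\le0.3\,\tau+Cp^{-3}N^2$. By \eqref{theta},
\[
J_0\le\frac{\|K-I\|^2}{1.8}-\frac\tau{4.4}\le-\frac\tau{20}+Cp^{-3}N^2 .
\]

ii) Let $\delta\le1$ be the least eigenvalue of $K$. We first show that a small $\delta$ forces $H$ to be small on a large subspace. This is a quantitative form of the eigenvalue matching of Connell and Farb \cite{CF2}.

Let $v$ be a unit eigenvector for $\delta$. Let $\Pi$ be the orthogonal projection of $\F^p$ onto the complement of the image of the matrix $v$. Choose a unit vector $\eta\in\F^q$ with $v^*v\eta=\lambda\eta$ and $\lambda\ge1/q$. Since $\Pi(uv^*-vu^*)v\eta=\lambda\Pi u\eta$, formula \eqref{bracket} gives
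\[
|\Pi u\eta|^2\le C|[u,v]|^2=C|Sv|^2\le Cp\ip{Sv}v .
\]
The left side is the squared norm of the projection of $u$ on $\pp'=\{w\eta^*:w\in\Pi\F^p\}$. This subspace has real dimension $n'\ge d(p-q)$. Averaging, we find that the trace of $H$ on $\pp'$ is at most $Cp\delta$. Take an orthonormal basis of $\pp$ which begins with a basis of $\pp'$. The inequalities of Hadamard and Jensen give
\[
\Theta_H\ge\sum_{i\le n'}\vartheta(H_{ii})\ge n'\big(-1-\log(Cp\delta/n')\big).
\]
Thus $\log(1/\delta)\le C(1+\Theta_H/p)$.

The eigenvalues of $H$ are positive with sum $n$. So $\tau\le n^2$, and $\tau\le2n\Theta_H$ by \eqref{theta}. Hence \eqref{K1} gives both
\[
\|K-I\|^2\le C\qquad\text{and}\qquad\|K-I\|^2\le C(1+\Theta_H)/p .
\]
For $\lambda\ge\delta$ we have $\vartheta(\lambda)\le4(\lambda-1)^2(1+\log(1/\delta))$, as one sees by treating $\lambda\ge\frac12$ and $\lambda<\frac12$ separately. Therefore
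\[
\Theta_K\le C\|K-I\|^2(1+\Theta_H/p)\le C(1+\Theta_H)/p .
\]
Finally $\Theta_H\ge\frac14\min(\tau,1)$ by \eqref{theta}. So $J_0\le C/p-\frac14\Theta_H\le C/p-\tau_0/16$, which proves ii).
\end{proof}

\begin{remark}\label{fails}
The error term in i) cannot be dropped. Suppose $q\ge3$ and let $\mu=(1+\sigma(A))\nu$, with $\sigma\in\mathcal C_0$ small. Then $H$ and $K$ commute with $\KK_p$. Taking partial traces over $\F^p$, one finds that, up to a common factor and additive scalars, they are the right multiplications by
\[
\E[2\kappa A+A^2]\qquad\text{and}\qquad\E\big[(\kappa-\tfrac{dq}2)A+\tfrac14A^2\big].
\]
The matrices $I,A,A^2$ are linearly independent. By Schur orthogonality, the traceless parts of $\E[A]$ and $\E[A^2]$ can be given arbitrary small values. As $\kappa\ne dq$, we can arrange $H=I\ne K$, and then $J_0>0$. So $\bary$ itself is not sharp. This remark is not used below.
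\end{remark}

\subsection{A Bochner formula}

Consider a vector $Q\in\pp$ whose coordinates are sums of products $\E[\phi]\E[\phi']$. Let $R:\pa X\to\pp$ be the function obtained by replacing each such product with $\phi\,\E[\phi']+\E[\phi]\,\phi'$. The moments occurring in $R$ are regarded as constants. By Lemma \ref{influence}, $Q$ has the influence function
\begin{equation}\label{Qdot}
\dot Q=R+\sum_i\psi_i\,\E[\pa_iR].
\end{equation}
We define $\Div Q=\sum_i\E[D_iR_i]$.

\begin{proposition}\label{bochner}
There is a $\KK$-equivariant vector $Q$ of this form such that $\Div Q\ge N^2$ and, whenever $H\le2I$,
\begin{equation}\label{Qbounds}
|Q|\le Cp^{-1/2}N,\qquad |R|\le C\sqrt p\,N,\qquad |\pa_vR|\le C\sqrt p\,N|v| .
\end{equation}
\end{proposition}

\begin{proof}
Let $(k_\beta)$ be an orthonormal basis of $\kk_q$. Define three vectors by
\begin{align*}
\ip{Q_0}v&=-\sum_{\alpha,\beta}\E[D_{[k_\beta,v]}\sigma_\alpha]\;\E[\pa_{k_\beta}\sigma_\alpha],\\
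\ip{Q_1}v&=\sum_\alpha\E[D_v\sigma_\alpha]\;\E[\sigma_\alpha],\\
\ip{Q_2}v&=\sum_{j,\alpha}\E[D_vD_j\sigma_\alpha]\;\E[D_j\sigma_\alpha].
\end{align*}
The sums run over orthonormal bases of $\KK$-modules, so these vectors are equivariant. Since $\mathcal F$ is connected and $W\subset\mathcal C_0$, the operator $-\sum\pa_{k_\beta}^2$ on $W$ has a least eigenvalue $\lambda_1>0$. It does not depend on $p$. By Lemma \ref{identities} ii),
\[
\Div Q_0=dp\sum_{\alpha,\beta}\E[\pa_{k_\beta}\sigma_\alpha]^2-\sum_{i,\alpha,\beta}\E[D_{[k_\beta,v_i]}\sigma_\alpha]\,\E[D_i\pa_{k_\beta}\sigma_\alpha].
\]
Writing $\Delta=\sum D_i^2$, we also have
\[
\Div Q_1=|M_1|^2+\sum_\alpha\E[\Delta\sigma_\alpha]\,\E[\sigma_\alpha],\qquad
\Div Q_2=|M_2|^2+\sum_{j,\alpha}\E[\Delta D_j\sigma_\alpha]\,\E[D_j\sigma_\alpha].
\]
By Lemma \ref{identities} i), $\Delta$ is the Casimir operator of $\kk$. On $W$ its operator norm is at most $C$. On $\pp$, the Casimir operator of $\kk$ has quadratic form $-\sum_j|[v,v_j]|^2$, so its operator norm is at most $4n$. Its operator norm on $\pp\otimes W$ is then at most $Cp$. The map $v\otimes\sigma\mapsto D_v\sigma$ is $\KK$-equivariant. Consequently, for some $C_0$ independent of $p$,
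\begin{align*}
\Div Q_0&\ge\lambda_1p|M_0|^2-C_0|M_1|^2,\\
\Div Q_1&\ge|M_1|^2-C_0|M_0|^2,\\
\Div Q_2&\ge|M_2|^2-C_0p|M_1|^2 .
\end{align*}
Put $C_1=1+C_0+2C_0/\lambda_1$ and
\[
Q=\frac2{\lambda_1p}\,Q_0+\frac{C_1}p\,Q_1+\frac1{p^2}\,Q_2 .
\]
Then $\Div Q\ge N^2$ as soon as $p\ge C_0C_1$.

The vectors $Q_0$ and $Q_1$ are bilinear in $(M_1,M_0)$, and $Q_2$ is bilinear in $(M_2,M_1)$. These bilinear maps have norm at most $C$. Thus
\begin{align*}
|Q|&\le Cp^{-1}|M_1||M_0|+Cp^{-2}|M_2||M_1|,\\
|R|&\le Cp^{-1}\big(|\Phi_1||M_0|+|M_1||\Phi_0|\big)+Cp^{-2}\big(|\Phi_2||M_1|+|M_2||\Phi_1|\big).
\end{align*}
The second bound also holds for $\pa_vR$, with $\pa_v\Phi_r$ in place of $\Phi_r$. Now \eqref{Qbounds} follows from \eqref{crude} and \eqref{M1}.
\end{proof}

\subsection{The corrected barycentre}

Fix a function $\chi:\R\to[0,1]$ which is the square of a smooth function, equals $1$ on $(-\infty,\tau_0/2]$ and vanishes on $[\tau_0,\infty)$. Then $|\chi'|\le C\sqrt\chi$. Define
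\[
\cen(\mu)=\exp_{\bary(\mu)}(z),\qquad z=-\eps\,\chi(\tau)\,Q,\qquad \eps=p^{-5/2}.
\]
This map is regular and equivariant.

\begin{proposition}\label{jacobian}
The map $\cen$ has influence functions for which $J=\frac12\log\det\Sigma_\mu$ satisfies
\[
J\le-\tfrac1{40}\min(\tau,\tau_0)\quad\text{for all }\mu,\qquad
J\le-\tfrac14\eps N^2\quad\text{if }\tau\le\tau_0/2 .
\]
\end{proposition}

\begin{proof}
If $\tau\ge\tau_0$, then $\chi$ and $\chi'$ vanish. We take $\Psi=\psi$ and apply Lemma \ref{J0} ii). From now on $\tau\le\tau_0$, so the eigenvalues of $H$ and $K$ lie in $[0.9,1.1]$ and $|\psi|\le C$.

\smallskip
\emph{Size of the displacement.} Apply Lemma \ref{influence} to $H$, using $|u|\le Cp$ and $|\pa_vu|\le Cp|v|$. This gives an influence function of $\tau$ with $|\dot\tau|\le Cp\sqrt\tau$. By \eqref{Qdot} and \eqref{Qbounds}, $|\dot Q|\le C\sqrt p\,N$. The vector $z$ has the influence function $\dot z=-\eps(\chi\dot Q+\chi'\dot\tau Q)$. Hence
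\begin{equation}\label{zbounds}
|z|\le C\eps\chi\,p^{-1/2}N,\qquad |\dot z|\le C\eps\sqrt{\chi p}\;N .
\end{equation}
Both quantities are at most $C/p$, because $N\le Cp$.

\smallskip
\emph{The determinant.} Let $Z=((\ad z)^2|_\pp)^{1/2}$, whose eigenvalues are at most $2|z|$. The Jacobi equation along $t\mapsto\exp_o(tz)$ shows that, after parallel transport to $o$, the map $\cen$ has the influence function
\begin{equation}\label{Psi}
\Psi=(\cosh Z)(\psi+\zeta),\qquad \zeta=\frac{\tanh Z}Z\,\dot z .
\end{equation}
We have $|\zeta|\le|\dot z|$, $|\zeta-\dot z|\le C|z|^2|\dot z|$ and $\log\det\cosh Z\le2n|z|^2$. Put
\[
\psi^\vee=c\,\Sigma_0^{-1}\psi=KH^{-1}u .
\]
Then $|\psi^\vee|\le Cp$ and $\E[\psi^\vee_i\psi_j]=\delta_{ij}$. The concave function $\log\det$ lies below its tangent at $\Sigma_0$, so
\[
J\le2n|z|^2+J_0+\E\ip{\psi^\vee}\zeta+\tfrac c2\,\E\ip{\Sigma_0^{-1}\zeta}\zeta .
\]
With \eqref{zbounds}, this yields
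\begin{equation}\label{Jfirst}
J\le J_0+\E\ip{\psi^\vee}{\dot z}+C\eps^2p^2\chi N^2 .
\end{equation}

\smallskip
\emph{The linear term.} By \eqref{Qdot} and $D_i=\pa_i+u_i$,
\[
\E\ip{\psi^\vee}{\dot Q}=\E\ip{\psi^\vee}R+\sum_i\E[\pa_iR_i]=\Div Q+\E\ip{\psi^\vee-u}R .
\]
By \eqref{K2},
\[
\E|\psi^\vee-u|^2=c\tr\big((K-H)H^{-1}(K-H)\big)\le Cp\,\big(\sqrt\tau+p^{-3/2}N\big)^2 .
\]
Proposition \ref{bochner} therefore gives
\[
\E\ip{\psi^\vee}{\dot Q}\ge(1-Cp^{-1/2})N^2-Cp\sqrt\tau\,N .
\]
For the term coming from the cutoff, note that $\E[\ip{\psi^\vee}Q^2]=c\ip{KH^{-1}KQ}Q\le CN^2$. Hence
\[
\big|\chi'\,\E[\dot\tau\ip{\psi^\vee}Q]\big|\le Cp\sqrt{\chi\tau}\,N .
\]

\smallskip
\emph{Conclusion.} Substitute these bounds in \eqref{Jfirst}. Since $\eps p^2=p^{-1/2}$, we obtain
\[
J\le J_0-(1-Cp^{-1/2})\,\eps\chi N^2+C\eps p\sqrt{\chi\tau}\,N
\le J_0-\tfrac12\eps\chi N^2+Cp^{-1/2}\tau .
\]
By Lemma \ref{J0} i),
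\[
J\le-\big(\tfrac1{20}-Cp^{-1/2}\big)\tau+\big(Cp^{-3}-\tfrac12p^{-5/2}\chi\big)N^2 .
\]
If $\tau\le\tau_0/2$, then $\chi=1$ and $J\le-\tau/40-\eps N^2/4$. If $\tau_0/2\le\tau\le\tau_0$, then $p^{-3}N^2\le C/p\le C\tau/p$, and again $J\le-\tau/40$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Fix $p$ large enough for all the preceding estimates. Property a) of Definition \ref{sharp} is contained in Proposition \ref{jacobian}. If $J\to0$ along a sequence of measures, the same proposition gives first $\tau\to0$ and then $N\to0$. So $K\to I$ by \eqref{K2}, and $\Sigma_\mu\to I$ by \eqref{sigma0}, \eqref{zbounds} and \eqref{Psi}. This is b). The bounds on $\psi$, $\dot\tau$, $z$ and $\dot z$ found above give c) with $\tau_1=\tau_0$.
\end{proof}

\section{The volume of representations}

In a given rank $q\ge2$, only finitely many irreducible symmetric spaces of noncompact type are not of the form $X_{p,q}$ \cite[Chapter X]{Hel}. In view of Proposition \ref{rankone} and Theorem \ref{key}, Theorem \ref{main} is therefore a consequence of the following statement.

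\begin{theorem}\label{reduction}
If every irreducible factor of $X$ has dimension at least $3$ and has a sharp barycentre, then conclusions i) and ii) of Theorem \ref{main} hold.
\end{theorem}

The proof of the inequality and the first two steps of the equality case follow the scheme of \cite{BCG95,BCG07}.

Rescale $g_0$ so that $c=1$ on each factor. Then $\Ent(X,g_0)^2=\sum\Ent(X_i)^2=n$. Let $\Gamma=\pi_1(Y)$, and let $G$ now denote the identity component of $\Isom(X)$. It is the product of the corresponding groups of the factors. The subgroup $\Gamma_0=\rho^{-1}(G)$ is normal and of finite index. Passing to the associated cover multiplies both sides of i) by that index. We may thus assume $\rho(\Gamma)\subset G$ until the last step.

We give $\pa X=\prod\pa X_i$ the product measures $\nu_x$. For an absolutely continuous probability measure $\mu$ on $\pa X$, let $\cen(\mu)\in X$ be the point whose coordinates are the sharp barycentres of the marginals of $\mu$. This map has the influence function $\Psi(\theta)=(\Psi_i(\theta_i))_i$. The diagonal blocks of $\Sigma=\int\Psi\otimes\Psi\,\dd\mu$ are the operators $\Sigma_i$ of the marginals.

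\begin{lemma}\label{CS}
Let $y\mapsto\mu_y$ be a family of such measures on an $n$-dimensional Riemannian manifold. Suppose it is differentiable in $L^1$ at $y$, with differential $\xi\mu_y$, where $\xi$ is square integrable. Put $\mathcal I=\int\xi\otimes\xi\,\dd\mu_y$ and $F(y)=\cen(\mu_y)$. Then, at $y$,
\[
|\Jac F|^2\le\det\mathcal I\,\det\Sigma\le\det\mathcal I\prod_i\det\Sigma_i\le\det\mathcal I,
\qquad \|\dd F\|_{\rm op}^2\le\|\Sigma\|_{\rm op}\|\mathcal I\|_{\rm op}.
\]
\end{lemma}

\begin{proof}
We have $\dd F(w)=\int\xi(w)\Psi\,\dd\mu_y$. By the Cauchy--Schwarz inequality, $\dd F=\Sigma^{1/2}O\,\mathcal I^{1/2}$ for some $O$ with $\|O\|_{\rm op}\le1$. Fischer's inequality bounds $\det\Sigma$ by the product of the determinants of its diagonal blocks.
\end{proof}

\noindent\emph{Proof of the inequality.}
Let $s>s'>\Ent(Y,g)$ and $y_0\in\wt Y$. By \cite{GW} there is a smooth function $b$ on $\wt Y$ with $|\dd b|\le s$ and $|b-s'\operatorname{dist}(\cdot,y_0)|\le1$. Put
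\[
t_\gamma(y)=\frac{e^{-b(\gamma^{-1}y)}}{\sum_{\gamma'\in\Gamma}e^{-b(\gamma'^{-1}y)}},\qquad
\mu_y=\sum_{\gamma\in\Gamma}t_\gamma(y)\,\nu_{\rho(\gamma)o},\qquad F_s(y)=\cen(\mu_y).
\]
The series and their first derivatives converge locally uniformly. So $F_s$ is of class $C^1$, and it is $\rho$-equivariant. The function $\xi$ is the conditional expectation of $\dd\log t_\gamma$ given $\theta$, for the probability measure $t_\gamma\nu_{\rho(\gamma)o}$ on $\Gamma\times\pa X$. Also $\dd\log t_\gamma$ is obtained by subtracting the mean from a family of covectors of norm at most $s$. Hence
\begin{equation}\label{trace}
\tr\mathcal I\le\sum_\gamma t_\gamma|\dd\log t_\gamma|^2\le s^2 .
\end{equation}
Lemma \ref{CS} gives $|\Jac F_s|\le(s/\sqrt n)^n$. Integrate over $Y$ and let $s$ decrease to $\Ent(Y,g)$.\qed

\medskip
\noindent\emph{Proof of the case of equality.}
An equivariant homothety clearly gives equality. Conversely, suppose that equality holds and $\vol(\rho)\ne0$. After rescaling $g$ and choosing the orientation, we have $\Ent(Y,g)=\sqrt n$ and $\vol(\rho)=\vol(Y,g)$. Take $s_k\downarrow\sqrt n$ and write $F_k=F_{s_k}$.

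\medskip
\noindent\textbf{Step 1: almost everywhere convergence.}
The functions $(s_k/\sqrt n)^n-\Jac F_k$ are nonnegative, and their integrals over $Y$ tend to $0$. Along a subsequence, $\Jac F_k\to1$ almost everywhere. At such a point, Lemma \ref{CS} and \eqref{trace} show that $\det\mathcal I$, $\det\Sigma$ and all the $\det\Sigma_i$ tend to $1$. By property b), $\tau\to0$ for each marginal, and $\tr\Sigma\to n$. Thus both $\mathcal I$ and $\Sigma$ have determinant tending to $1$ and trace tending to $n$, so they tend to the identity. Hence $\limsup\|\dd F_k\|_{\rm op}\le1$. It follows that the distance from $\dd F_k$ to the orientation-preserving linear isometries tends to $0$ almost everywhere.

\medskip
\noindent\textbf{Step 2: a uniform Lipschitz bound.}
Fix a factor, and let $f_k(y)$ be the value of $\tau$ at the corresponding marginal of $\mu_y$, for $s=s_k$. This is a $C^1$ function on $Y$. By property c) and \eqref{trace}, its gradient is bounded independently of $k$ on $\{f_k\le\tau_1\}$. So the functions $\min(f_k,\tau_1)$ are uniformly Lipschitz. They tend to $0$ almost everywhere, hence uniformly. For large $k$, property c) therefore applies at every point and in every factor, and the maps $F_k$ are uniformly Lipschitz.

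\medskip
\noindent\textbf{Step 3: convergence to an isometry.}
Choose $a_k\in G$ with $a_kF_k(y_0)=o$. A subsequence of $a_kF_k$ converges locally uniformly to a map $F:\wt Y\to X$.

We use the Riemannian form of Reshetnyak's theorem, due to Kupferman, Maor and Shachar \cite{KMS}. It concerns $W^{1,2}$ maps between compact oriented Riemannian manifolds of equal dimension, possibly with boundary. If the distance from their differentials to the orientation-preserving isometries tends to $0$ in $L^2$, then a subsequence converges in $W^{1,2}$ to a smooth isometric immersion.

By Steps 1 and 2, this applies to the maps $a_kF_k$ from a small closed ball of $\wt Y$ to a large closed ball of $X$. So $F$ is a local isometry. Since $\wt Y$ is complete and $X$ is simply connected, $F$ is an isometry onto $X$.

\medskip
\noindent\textbf{Step 4: identification of the representation.}
By equivariance, $a_k\rho(\gamma)a_k^{-1}$ converges to $\rho_\infty(\gamma)=F\gamma F^{-1}$ for every $\gamma\in\Gamma$. The homomorphism $\rho_\infty$ embeds $\Gamma$ as a cocompact lattice in $G$, and $G$ has no factor which is compact or locally isomorphic to $\mathrm{SL}_2(\R)$. Weil's local rigidity theorem \cite{Wei} states that every homomorphism sufficiently close to such an embedding is conjugate to it. Hence $\rho=a\rho_\infty a^{-1}$ for some $a\in G$, and $f=aF$ is a $\rho$-equivariant isometry.

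Finally we drop the assumption $\rho(\Gamma)\subset G$. We have found an isometry $f$ which is equivariant under $\Gamma_0$. For $\gamma\in\Gamma$, the isometry $\rho(\gamma)^{-1}f\gamma f^{-1}$ commutes with the cocompact group $\rho(\Gamma_0)$, so its displacement is bounded. As $X$ has no Euclidean factor, it is the identity. Thus $f$ is equivariant under $\Gamma$.\qed

\section{Applications}

Throughout this section, $(M,g_0)$ is a closed $n$-manifold covered by a space $X$ as in Theorem \ref{main}.

\begin{corollary}\label{degree}
Let $M$ and $Y$ be oriented, and let $f:Y\to M$ be a continuous map of nonzero degree. Then
\[
\Ent(Y,g)^n\vol(Y,g)\ge|\deg f|\,\Ent(M,g_0)^n\vol(M,g_0).
\]
Equality holds if and only if, after rescaling $g$, the map $f$ is homotopic to a Riemannian covering.
\end{corollary}

\begin{proof}
The representation $f_*$ has volume $\deg(f)\vol(M,g_0)$. In the case of equality, the equivariant homothety of Theorem \ref{main} descends to a covering $Y\to M$. It is homotopic to $f$ because $X$ is contractible.
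\end{proof}

Corollary \ref{minent} is the case of the identity map. If $M$ is not orientable, one applies the theorem to the orientation cover; the last paragraph of Step 4 shows that the resulting isometry is equivariant under all of $\pi_1(M)$.

By Manning's theorem \cite{Man}, the topological entropy of a geodesic flow is at least the volume entropy, with equality in nonpositive curvature. This gives a dynamical version.

\begin{corollary}
Among the metrics on $M$ with the same volume as $g_0$, the topological entropy of the geodesic flow is minimal exactly for those isometric to $g_0$.
\end{corollary}

The spherical volume $T(M)$ of \cite{BCG91} is the infimum of $\vol(M,g_\Phi)$ over the Lipschitz $\pi_1(M)$-equivariant maps $\Phi$ from $X$ to the unit sphere of $L^2(X)$. Here $g_\Phi$ is the pull-back of the Hilbert metric.

\begin{corollary}
$\displaystyle T(M)=\Big(\frac{\Ent(M,g_0)^2}{4n}\Big)^{n/2}\vol(M,g_0)$.
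\end{corollary}

\begin{proof}
Normalise $\Ent(M,g_0)^2=n$. The upper bound is the usual one \cite{BCG91}. For $s>\sqrt n$, the normalised functions $e^{-s\operatorname{dist}(y,\cdot)/2}$ define a map with $\tr_{g_0}g_\Phi\le s^2/4$, and we let $s\downarrow\sqrt n$.

For the lower bound we may pass to a finite cover and assume $\pi_1(M)\subset G$. Given $\Phi$, put $\mu_y=\int_X\Phi_y(x)^2\,\nu_x\,\dd x$. At the points where $\Phi$ is differentiable, the Cauchy--Schwarz inequality gives $\mathcal I\le4g_\Phi$. The map $F(y)=\cen(\mu_y)$ is locally Lipschitz and equivariant. By Lemma \ref{CS},
\[
\vol(M,g_0)=\int_MF^*\omega\le2^n\vol(M,g_\Phi).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCG91} G.~Besson, G.~Courtois and S.~Gallot, Volume et entropie minimale des espaces localement sym\'etriques, \emph{Invent. Math.} 103 (1991), 417--445.

\bibitem{BCG95} G.~Besson, G.~Courtois and S.~Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, \emph{Geom. Funct. Anal.} 5 (1995), 731--799.

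\bibitem{BCG07} G.~Besson, G.~Courtois and S.~Gallot, In\'egalit\'es de Milnor--Wood g\'eom\'etriques, \emph{Comment. Math. Helv.} 82 (2007), 753--803.

\bibitem{CF1} C.~Connell and B.~Farb, Minimal entropy rigidity for lattices in products of rank one symmetric spaces, \emph{Comm. Anal. Geom.} 11 (2003), 1001--1026.

\bibitem{CF2} C.~Connell and B.~Farb, The degree theorem in higher rank, \emph{J. Differential Geom.} 65 (2003), 19--59; erratum, ibid. 105 (2017).

\bibitem{CF3} C.~Connell and B.~Farb, Some recent applications of the barycenter method in geometry, arXiv:math/0204093.

\bibitem{DE} A.~Douady and C.~Earle, Conformally natural extension of homeomorphisms of the circle, \emph{Acta Math.} 157 (1986), 23--48.

\bibitem{GW} R.~Greene and H.~Wu, $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions, \emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979), 47--84.

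\bibitem{Ham} F.~Hampel, The influence curve and its role in robust estimation, \emph{J. Amer. Statist. Assoc.} 69 (1974), 383--393.

\bibitem{Hel} S.~Helgason, \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, 1978.

\bibitem{Jan} H.~C.~Jang, Entropy stability for products of negatively curved symmetric spaces, arXiv:2410.10982.

\bibitem{Kna} A.~Knapp, \emph{Representation Theory of Semisimple Groups}, Princeton University Press, 1986.

\bibitem{KMS} R.~Kupferman, C.~Maor and A.~Shachar, Reshetnyak rigidity for Riemannian manifolds, \emph{Arch. Ration. Mech. Anal.} 231 (2019), 367--408.

\bibitem{Man} A.~Manning, Topological entropy for geodesic flows, \emph{Ann. of Math.} 110 (1979), 567--573.

\bibitem{Mat} Y.~Matsushima, On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces, \emph{Ann. of Math.} 75 (1962), 312--330.

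\bibitem{Mer} L.~Merlin, Minimal entropy for uniform lattices in product of hyperbolic planes, \emph{Comment. Math. Helv.} 91 (2016), 107--129.

\bibitem{Mil} J.~Milnor, On the existence of a connection with curvature zero, \emph{Comment. Math. Helv.} 32 (1958), 215--223.

\bibitem{Rua} Y.~Ruan, The Cayley hyperbolic space and volume entropy rigidity, arXiv:2203.14418.

\bibitem{Son} A.~Song, Spherical volume and spherical Plateau problem, arXiv:2202.10636.

\bibitem{Wei} A.~Weil, On discrete subgroups of Lie groups II, \emph{Ann. of Math.} 75 (1962), 578--602.

\bibitem{Woo} J.~Wood, Bundles with totally disconnected structure group, \emph{Comment. Math. Helv.} 46 (1971), 257--273.

\end{thebibliography}

\end{document}
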